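\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newcommand{\hop}{\operatorname{hop}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}

\title{Steiner Point Removal in $K_r$-Minor-Free Graphs\\ with Distortion $(\log r)^{O(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Steiner point removal (SPR) problem asks to replace a weighted graph by a minor whose vertices are $k$ prescribed terminals, while stretching the distances between terminals as little as possible.
Filtser \cite{Fil18} proved that distortion $O(\log k)$ is always achievable.
For $K_r$-minor-free graphs, Chang, Conroy, Le, Milenkovi\'c, Solomon and Than \cite{CCL24} obtained distortion $2^{O(r\log r)}$, independent of $k$.
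We reduce this bound to $(\log r)^{O(1)}$, still independent of $k$. The new bound is optimal up to the constant in the exponent.
\end{abstract}

\section{Introduction}
Often only a few vertices of a large network are of interest, and one would like to discard the others without losing the distances or the topology of the network. The \emph{Steiner point removal} (SPR) problem is a basic form of this task. The input is a graph $G=(V,E)$ with positive edge lengths and a set $K\subseteq V$ of $k$ terminals. A solution with \emph{distortion} $\alpha$ is a weighted minor $M$ of $G$ on the vertex set $K$ such that
\[
d_G(u,v)\le d_M(u,v)\le \alpha\cdot d_G(u,v)\qquad\text{for all }u,v\in K .
\]

The problem originates in the work of Gupta \cite{Gup01}, who achieved distortion $8$ for trees. Chan, Xia, Konjevod and Richa \cite{CXKR06} proved a matching lower bound. For general graphs, Kamma, Krauthgamer and Nguyen \cite{KKN15} obtained distortion $O(\log^5k)$, Cheung \cite{Che18} obtained $O(\log^2k)$, and Filtser \cite{Fil18} obtained $O(\log k)$. Chen and Tan \cite{CT24} showed that the distortion must grow with $k$. Chandrasekaran, Chekuri, Chen and Zhu \cite{CCCZ26} recently sharpened their lower bound to $\Omega(\sqrt{\log k})$.

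A main reason to ask for a minor is that it inherits the excluded minors of $G$. It was therefore asked early on whether $K_r$-minor-free graphs admit a distortion that depends on $r$ alone \cite{CXKR06,BG08}. After positive answers for outerplanar graphs \cite{BG08} and series-parallel graphs \cite{HL22}, Chang et al.\ \cite{CCL24} settled the question with the bound $2^{O(r\log r)}$. To our knowledge, no better bound independent of $k$ has been published, even for graphs of treewidth $r$. The instance of \cite{CCCZ26} has $2k$ vertices, so it gives a lower bound of $\Omega(\sqrt{\log r})$. These two bounds are doubly exponentially far apart.

We prove that every $K_r$-minor-free instance has a solution with distortion $(\log r)^{O(1)}$ (Theorem~\ref{thm:spr}). The optimal distortion is thus $(\log r)^{\Theta(1)}$. In particular, the distortion is polylogarithmic in the treewidth, and polylogarithmic in the genus. Our exponent is large, so the theorem does not improve on $O(\log k)$ for general graphs, and we make no claim about running time. It remains open whether $O(\log r)$, or even $O(\sqrt{\log r})$, is achievable.

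\subsection{Related Work}
Englert et al.\ \cite{EGK14} used padded decompositions to construct random terminal minors with small \emph{expected} distortion. Conroy and Filtser \cite{CF25} showed that $K_r$-minor-free graphs have padding parameter $O(\log r)$. Together these results give polylogarithmic expected distortion for each pair of terminals. Theorem~\ref{thm:spr} gives a single minor that is good for all pairs.

Filtser \cite{Fil20} reduced SPR to the construction of scattering partitions, and Chang et al.\ \cite{CCL24} extended the reduction to shortcut partitions. We follow the same plan. Our partitions are weaker than shortcut partitions, since we bound only the weak diameter of clusters, and our few-hop routes may leave the shortest path. We therefore include a separate reduction. Contracting connected sets so that each of a given family of connected subgraphs is crossed in few hops is also the theme of recent work on string graphs \cite{Dav25,CCTZ25}.

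Several of our tools are adapted from earlier work. Lemma~\ref{lem:color} is the standard network decomposition (see \cite{LS93}). Lemma~\ref{lem:few} is a deterministic form of the slice-counting argument of \cite{Fil18}. Lemma~\ref{lem:hull} uses the girth argument behind greedy spanners \cite{ADD93}. Section~\ref{sec:build} uses protrusion decompositions \cite{BFL16}, Baker's layering method \cite{Bak94}, and the polynomial version of the graph minor structure theorem \cite{GSW25}.

\subsection{Technical Ideas}
We look for a partition into connected clusters of diameter $\alpha\Delta$ such that vertices at distance $\Delta$ are at most $\alpha$ hops apart once the clusters are contracted. We obtain it by self-improvement. Suppose that some value $\alpha$ is achievable at every scale, and contract a partition for the finer scale of about $\Delta/\alpha^2$. Paths of length $\Delta$ can then be replaced by walks with $L=O(\alpha^3)$ edges, which we call \emph{threads}. If threads can be handled at cost $L^{1/6}(\log rL)^{O(1)}$, then $\alpha$ improves to about $\sqrt{\alpha}\,(\log r\alpha)^{O(1)}$. The best $\alpha$ is then polylogarithmic in $r$. So we may lose a small power of $L$, provided that we lose only logarithmic factors in $r$.

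Threads are handled in two rounds. The first round arranges the clusters along a rooted tree, and it helps to view descent in this tree as the passage of time. At any time, only $N=(rL)^{O(1)}$ old clusters touch the part of the graph that is still to be processed. Moreover, two such clusters that are close through this part are already a few hops apart. The remaining difficulty comes from threads that climb through many nodes of the tree.

In the second round we shorten such a thread by contracting a route along it, up to a chosen tree node called its \emph{mark}. When routes collide, the older mark wins. A route that loses a vertex can continue along the winner, which may in turn lose to a still older mark. The number of hops is therefore governed by the number of distinct marks used by nearby threads.

The key step is to make nearby threads agree on their marks. We show that every vertex can choose a node not far above it, so that nearby vertices on one branch choose only $O(\log N)$ distinct nodes. This bound does not depend on the height of the tree, which is why our result does not depend on $k$. We compose such choices over a constant number $q$ of scales. Nearby threads then use only $L^{1/(q-1)}(\log N)^{O(q)}$ marks.

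\section{Preliminaries}
The main notation is collected in Appendix~\ref{app:index}. Graphs are finite and undirected, logarithms are in base $2$, and we assume $r\ge5$. We write $d_G$ for shortest-path distance, which counts edges if $G$ is unweighted.

A \emph{clustering} $\cC$ of $G$ is a partition of its vertices into connected sets. The quotient $G/\cC$ is the unweighted graph obtained by contracting these sets. We write $\hop(u,v)$ for the distance in $G/\cC$ between the clusters of $u$ and $v$. A clustering with exactly one terminal in each cluster defines a minor $M$ on $K$, in which an edge $\{u,v\}$ gets length $d_G(u,v)$. Such a minor never shortens distances.

In a tree decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a node is the graph induced by its bag, with each incident adhesion set made into a clique. A \emph{layering} assigns integers to the vertices so that adjacent vertices differ by at most $1$.

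Gorsky, Seweryn and Wiederrecht \cite{GSW25} proved that $K_r$-minor-free graphs are clique-sums of almost-embeddable graphs with all parameters polynomial in $r$. Dujmovi\'c, Morin and Wood \cite{DMW17} proved that an almost-embeddable graph without apices has layered treewidth polynomial in its parameters. We use only the following combination of these results.

\begin{fact}[\cite{GSW25,DMW17}]\label{fact:structure}
There is a constant $\kappa$ such that every $K_r$-minor-free graph has a tree decomposition with the following properties. Every adhesion set has size at most $r^\kappa$. Every torso has a set of at most $r^\kappa$ \emph{apices}, whose removal leaves a graph with a layering in which any $j$ consecutive layers induce treewidth less than $jr^\kappa$.
\end{fact}

\subsection{Threads}
A \emph{thread system} of length $L$ in a graph $G$ is a family of walks, called \emph{threads}, with at most $L$ edges each. It must contain every single vertex and every single edge, and be closed under reversal and under taking subwalks. Let $\delta(u,v)$ be the least number of threads whose concatenation is a walk from $u$ to $v$. A \emph{$B$-clustering} is a clustering in which
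\begin{itemize}
\item every cluster has $\delta$-diameter at most $B$, and
\item $\hop(u,v)\le B$ whenever $u$ and $v$ are the ends of a thread.
\end{itemize}

An induced subgraph inherits the threads that it contains. A quotient inherits the images of all threads, with consecutive repetitions suppressed. Suppose that the clusters of $\cC$ have diameter at most $B_1$, and that $G/\cC$ has a clustering of diameter at most $B_2$. The composed clustering of $G$ then has diameter at most $(B_1+1)(B_2+1)$, and its hop distances are no larger than those of $\cC$.

The next three lemmas are proved in Appendix~\ref{app:tools}.

\begin{lemma}\label{lem:color}
Let $\sigma>0$. Any set of at most $N$ points in a metric space can be split into groups of diameter at most $2\sigma\log N$, colored with at most $\log N+1$ colors, so that distinct groups of the same color are at distance greater than $\sigma$.
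\end{lemma}

\begin{lemma}\label{lem:few}
Given $m\ge2$ threads, there is a clustering of $\delta$-diameter $O(\log m)$ in which the ends of each of these threads are at most $\log(8m)$ hops apart.
\end{lemma}

\begin{lemma}\label{lem:hull}
Let $H$ be an unweighted graph, let $X_0$ be a set of at most $m$ vertices, and let $R\ge2$. There is a set $X\supseteq X_0$ with $|X|\le 11Rm$ such that
\[
d_{H[X]}(u,v)\le\Lambda\cdot d_H(u,v)\qquad\text{for all }u,v\in X\text{ with }d_H(u,v)\le R,
\]
where $\Lambda=O(\log^2(Rm))$.
\end{lemma}

\section{The Construction}\label{sec:construction}
We prove three theorems, each of which is derived from the next one.

\begin{theorem}\label{thm:spr}
For every $K_r$-minor-free graph with positive edge lengths and every set of terminals, the SPR problem has a solution with distortion $(\log r)^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:weighted}
There is $\alpha=(\log r)^{O(1)}$ such that every $K_r$-minor-free graph $G$ with edge lengths in $(0,1]$ has a clustering of $d_G$-diameter at most $\alpha$ in which $\hop(u,v)\le\alpha$ whenever $d_G(u,v)\le1$.
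\end{theorem}

\begin{theorem}\label{thm:threads}
For every $\eps>0$ there is a constant $C$ such that every $K_r$-minor-free graph with a thread system of length $L$ has an $L^{\eps}(\log rL)^C$-clustering.
\end{theorem}

The proof of Theorem~\ref{thm:threads} passes through the following structure. A \emph{hierarchy} of an unweighted graph $\Gamma$ is a rooted tree, together with a partition $\{S_t\}$ of $V(\Gamma)$ indexed by its nodes. A vertex $v\in S_t$ is \emph{born} at $\beta(v)=t$. We write $s\preceq t$ if $s$ is an ancestor of $t$ or equals $t$, and then $[s,t]$ is the tree path between them, called an \emph{interval}. ``Higher'' means closer to the root. We require that adjacent vertices are born at comparable nodes. Consequently, every walk has a \emph{top} node: the birth node of one of its vertices, which is an ancestor of all its other birth nodes. Set
\[
U_t=\{v:\ t\preceq\beta(v)\},\qquad O_t=V(\Gamma)\setminus U_t,\qquad
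\partial_t=\{v\in O_t:\ v\text{ has a neighbor in }U_t\}.
\]
Vertices of $\partial_t$ are born at proper ancestors of $t$. The \emph{width} of the hierarchy is $\max_t|\partial_t|$.

Suppose that $\Gamma$ has a thread system, and let $\lambda$ be a positive integer. The hierarchy is \emph{$(R,\lambda)$-linked} if the following holds for every node $t$.
\begin{quote}
If a walk made of $j\le R$ threads has its ends in $S_t\cup\partial_t$ and its interior in $U_t$, then its ends are joined by a path of at most $\lambda j$ edges in $\Gamma[S_t\cup\partial_t]$.
\end{quote}
Define $\delta_t$ like $\delta$, but using only threads whose interior vertices lie in $U_t$. Single edges always qualify. So $\delta_t$ is a metric, and $\delta\le\delta_s\le\delta_t\le d_\Gamma$ for $s\preceq t$.

\begin{claim}\label{clm:link}
In an $(R,\lambda)$-linked hierarchy, if $x,y\in S_t\cup O_t$ and $\delta_t(x,y)\le R$, then $d_\Gamma(x,y)\le\lambda\,\delta_t(x,y)$.
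\end{claim}
\begin{proof}
A walk realizing $\delta_t(x,y)$ can visit $O_t$ only at the ends of its threads. Cut it at these visits. Each piece either has at most one edge, or has its interior in $U_t$ and its ends in $S_t\cup\partial_t$. Apply the definition to the pieces of the second kind.
\end{proof}

\begin{lemma}\label{lem:main}
For every integer $q\ge2$ there is a constant $C_q$ with the following property. Let $\Gamma$ have a thread system of length $L$ and an $(R,\lambda)$-linked hierarchy of width at most $N$, where $N\ge2^{10}$. Set $B=L^{1/(q-1)}(\lambda\log N)^{C_q}$. If $R\ge B$, then $\Gamma$ has a $B$-clustering.
\end{lemma}

Lemma~\ref{lem:main} is proved in Sections~\ref{sec:agree} and~\ref{sec:cluster}. Section~\ref{sec:build} constructs linked hierarchies and deduces Theorem~\ref{thm:threads}. Section~\ref{sec:distortion} deduces Theorems~\ref{thm:weighted} and~\ref{thm:spr}.

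\section{Agreement Properties}\label{sec:agree}
Fix a hierarchy of $\Gamma$ of width at most $N$, where $N\ge 2^{10}$, and set $J=3\lceil2\log N\rceil$. We will apply the next lemma to several auxiliary thread systems.

\begin{lemma}\label{lem:agree}
Let $\delta'$ be the metric of any thread system in $\Gamma$, and let $V'=\{x:\delta'(x,O_{\beta(x)})\le1\}$. There is a map $\pi$ from $V'$ to the nodes such that:
\begin{enumerate}
\item[(a)] $\pi(x)\preceq\beta(x)$ and $\delta'(x,O_{\pi(x)})\le J$ for every $x\in V'$;
\item[(b)] $\pi$ takes at most $J$ values on any set $X\subseteq V'$ of $\delta'$-diameter at most $1$ whose birth nodes are pairwise comparable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=J/3$. For $x\in V'$ and $i\ge1$, let $e_i(x)$ be the highest node $s\preceq\beta(x)$ with $\delta'(x,O_s)\le i$. Define the nested intervals
\[
I_l(x)=[e_{m+l+1}(x),\,e_{m-l}(x)],\qquad 0\le l\le m-1 .
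\]
Suppose that $x,y\in V'$ have comparable birth nodes and $\delta'(x,y)\le1$. Then $e_{i+1}(x)\preceq e_i(y)$. Indeed, this follows from the triangle inequality if $e_i(y)\preceq\beta(x)$, and otherwise $e_{i+1}(x)\preceq\beta(x)\prec e_i(y)$. The same holds with $x$ and $y$ exchanged. Hence
\begin{equation}\label{eq:nest}
I_l(y)\subseteq I_{l+1}(x)\qquad\text{for }l\le m-2 .
\end{equation}

For each node $t$ and each $0\le l\le m-1$ we define a set $\cM_l(t)$ of nodes on the path from the root to $t$. We proceed from the root down. Let $t^-$ denote the parent of $t$, with $\cM_l(t^-)=\emptyset$ if $t$ is the root.
\begin{itemize}
\item $\cM_0(t)$ is an inclusion-minimal subset of $\cM_0(t^-)\cup\{t\}$ that meets $I_0(x)$ for every $x\in V'\cap U_t$ with $e_m(x)\preceq t$.
\item $\cM_{l+1}(t)$ is an inclusion-minimal subset of $\cM_{l+1}(t^-)\cup\{t\}$ that meets every interval of the root-to-$t$ path containing at least four elements of $\cM_l(t)$.
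\end{itemize}
Such subsets exist, because each interval to be met either contains $t$ or already had to be met at $t^-$. A discarded node never returns, so
\begin{equation}\label{eq:decr}
s\in\cM_l(t')\ \text{ and }\ s\preceq t\preceq t'\quad\Longrightarrow\quad s\in\cM_l(t).
\end{equation}

Next we bound the sizes of these sets. In a minimal set meeting a family of intervals of a path, each element has an interval that contains no other element. The intervals of every second element are pairwise disjoint. So the set is at most twice as large as a largest disjoint subfamily. This gives $|\cM_{l+1}(t)|\le|\cM_l(t)|/2$.

For $z\in\partial_t$ and $1\le i\le m$, let $p(z,i)$ be the highest node $s\preceq t$ with $\delta'(z,O_s)\le i$. We claim that these at most $Nm$ nodes meet all the intervals in the definition of $\cM_0(t)$. Let $x\in V'\cap U_t$ with $e_m(x)\preceq t$. Take a walk of at most $m$ threads from $x$ to $O_{e_m(x)}\subseteq O_t$. Say that it first leaves $U_t$ at $z\in\partial_t$, during its $i$th thread, and let $p=p(z,m-i+1)$. The part of the walk after $z$ shows that $p\preceq e_m(x)$. Also $\delta'(x,O_p)\le m+1$, so $e_{m+1}(x)\preceq p$. Thus $p\in I_0(x)$, as claimed. It follows that $|\cM_0(t)|\le2Nm<2^{m-1}$, and therefore $\cM_{m-1}(t)=\emptyset$.

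For $x\in V'$, let $l(x)$ be the largest $l$ such that $I_l(x)$ meets $\cM_l(\beta(x))$. The value $l=0$ qualifies, so $0\le l(x)\le m-2$. Let $\pi(x)$ be any node in this intersection. It lies in $[e_{2m}(x),\beta(x)]$, which proves (a).

For (b), consider the vertices of $X$ with a given value $l$, and let $x$ be one of them with the highest birth node. For any such vertex $y$, \eqref{eq:nest} gives $\pi(y)\in I_{l+1}(x)$. In particular $\pi(y)\preceq\beta(x)\preceq\beta(y)$, so \eqref{eq:decr} gives $\pi(y)\in\cM_l(\beta(x))$. By the maximality of $l$, the interval $I_{l+1}(x)$ misses $\cM_{l+1}(\beta(x))$. Hence it contains at most three elements of $\cM_l(\beta(x))$. Summing over $l$ gives at most $3m=J$ values.
\end{proof}

\section{Clustering Analysis}\label{sec:cluster}
This section proves Lemma~\ref{lem:main}. Set
\[
c=\lceil L^{1/(q-1)}\rceil,\qquad \nu=4cJ^{q+1}+1,\qquad \rho=(2\lambda+3)\nu ,
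\]
and for $1\le h\le q$ set
\[
\rho_h=(7\lambda J)^{q-h}\rho,\qquad m_h=2\rho_1c^{h-1}.
\]
Finally set $A=9\lambda J\rho_1$. We have $A\le c(\lambda\log N)^{O(q)}$, so we can choose $C_q$ with $2^{q+1}A\le B$. Every application of Claim~\ref{clm:link} below is at distance at most $3J\rho_1\le A\le R$.

An \emph{$h$-step} is a walk with at most $m_h$ edges that is a concatenation of at most $\rho_h$ threads. The $h$-steps form a thread system. Let $\pi_h$ be the map that Lemma~\ref{lem:agree} provides for it. Every walk with at most $\rho_h$ edges is an $h$-step. Every thread is a $q$-step, since $m_q\ge L$.

\subsection{Schedules and rays}
If a walk $W$ has a vertex outside $U_t$, we denote the first such vertex by $W(t)$. A thread $Q$ \emph{spans} $[a,b]$ if it starts in $U_b$ and has a vertex outside $U_a$. In this case $Q(t)\in\partial_t$ for all $t\in[a,b]$, and
\begin{equation}\label{eq:along}
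\delta_s(Q(s),Q(t))\le1\qquad\text{for }a\preceq s\preceq t\preceq b .
\end{equation}

An interval $[a,b]$ spanned by $Q$ is \emph{$h$-short} for $Q$ if there is a walk $W$, made of at most $J$ $h$-steps, that starts at $Q(b)$ or at an earlier vertex of $Q$ and ends outside $U_a$. We call $W$ a \emph{guide}. It is also a guide for every subinterval. Going from $W(t)$ back to the start of $W$, and from there along $Q$, we obtain
\begin{equation}\label{eq:guide}
\delta_t(W(t),Q(t))\le J\rho_h+1\qquad\text{for }t\in[a,b].
\end{equation}

\begin{claim}\label{clm:base}
If $[a,b]$ is $1$-short for $Q$, then $d_\Gamma(Q(a),Q(b))\le6\lambda J\rho_1$.
\end{claim}
\begin{proof}
The guide has at most $Jm_1=2J\rho_1$ edges. By \eqref{eq:guide} and Claim~\ref{clm:link}, both $Q(a)$ and $Q(b)$ are within $\lambda(J\rho_1+1)$ edges of it.
\end{proof}

A \emph{schedule} consists of a thread $Q$ and nodes $t_1\preceq\dots\preceq t_{i+1}$, where $2\le i\le q$, such that
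\begin{itemize}
\item $Q$ spans $[t_1,t_{i+1}]$;
\item $[t_i,t_{i+1}]$ is $i$-short for $Q$;
\item for each $h<i$, the vertex $Q(t_{h+1})$ is in the domain of $\pi_h$, and $t_h=\pi_h(Q(t_{h+1}))$.
\end{itemize}
We call $t_1$ the \emph{mark} of the schedule and $[t_1,t_{i+1}]$ its \emph{range}. By Lemma~\ref{lem:agree}(a), for every $h<i$ we have $t_h\prec t_{h+1}$, and $[t_h,t_{h+1}]$ is $h$-short for $Q$.

Each schedule has a \emph{ray}, which is a walk from $Q(t_{i+1})$ to $Q(t_1)$ defined as follows. Start with $x_0=Q(t_{i+1})$. As long as $x_l\in U_{t_1}$, let $x_{l+1}=Q(\beta(x_l))$. The part of $Q$ from $x_l$ to $x_{l+1}$ has its interior in $U_{\beta(x_l)}$. By linkedness we can join $x_l$ to $x_{l+1}$ by a path of at most $\lambda$ edges inside $S_{\beta(x_l)}\cup\partial_{\beta(x_l)}$. The ray is the concatenation of these paths.

\begin{claim}\label{clm:ray}
Suppose that $t_1\preceq t$ and that the ray contains a vertex $u\in U_t$. Then $t$ lies in the range of the schedule, and $\delta_t(u,Q(t))\le\lambda+1$.
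\end{claim}
\begin{proof}
Let $u$ lie on the path from $x_l$ to $x_{l+1}$. Then $t\preceq\beta(u)\preceq\beta(x_l)\prec t_{i+1}$. So $t$ is in the range, and $x_l$ precedes $Q(t)$ on $Q$. Go from $u$ to $x_l$ in at most $\lambda$ edges, and then along $Q$.
\end{proof}

\paragraph{The clustering.}
\begin{enumerate}
\item For every node $s$, split $\partial_s$ into colored groups by Lemma~\ref{lem:color}, using the metric $\delta$ and $\sigma=2\lambda+3$. There are at most $J$ colors.
\item Give each schedule the \emph{label} $(t_1,\gamma)$, where $\gamma$ is the color of $Q(t_1)$ in $\partial_{t_1}$. The schedule offers this label to every vertex of its ray that lies in $U_{t_1}$.
\item Each vertex accepts the smallest label offered to it. Higher marks count as smaller, and ties are broken by color. The marks offered to a vertex are ancestors of its birth node, so they are comparable.
\item For each label, the connected components of the set of vertices accepting it are clusters. Vertices without a label are singleton clusters.
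\end{enumerate}

By Claim~\ref{clm:ray}, a vertex with label $(s,\gamma)$ is within $\delta$-distance $\lambda+1$ of a group of color $\gamma$ in $\partial_s$. By the choice of $\sigma$ this group is unique, and it is the same for adjacent vertices with this label. So every cluster has $\delta$-diameter at most $2\sigma\log N+2\lambda+2\le A\le B$. It remains to bound the hop distances.

\subsection{Bounding the number of marks}
\begin{lemma}\label{lem:count}
Consider a family of schedules whose ranges contain a node $t$, and whose vertices $Q(t)$ have pairwise $\delta_t$-distance at most $\rho$. If $t_2\prec t$ for all of them, then they have at most $4cJ^q$ distinct marks.
\end{lemma}

\begin{proof}
Each schedule has an index $h\ge2$ with $t\in[t_h,t_{h+1}]$, and then $[t_h,t]$ is $h$-short for its thread. Fix $h$, and consider only the schedules with this index. Let $Q^*$ be the thread of one whose node $t_h$ is highest, and let $W$ be a guide for its interval $[t_h,t]$.

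Let $Q$ be the thread of any of these schedules, and let $s$ be its node $t_h$. By \eqref{eq:along} and $\delta_s\le\delta_t$ we have $\delta_s(Q(s),Q^*(s))\le\rho+2$. Together with \eqref{eq:guide} this gives
\[
\delta_s(Q(s),W(s))\le\rho+J\rho_h+3\le3J\rho_h .
\]
By Claim~\ref{clm:link}, the vertex $Q(s)$ is within $3\lambda J\rho_h$ edges of $W$.

Cut $W$ into at most $2cJ$ pieces, each contained in one $h$-step and having at most $m_{h-1}/2$ edges. Assign each schedule to a piece within $3\lambda J\rho_h$ edges of its vertex $Q(t_h)$. Any two vertices assigned to the same piece are joined by a walk with at most
\[
\rho_h+6\lambda J\rho_h\le\rho_{h-1}\ \text{ threads}\qquad\text{and}\qquad
m_{h-1}/2+6\lambda J\rho_h\le m_{h-1}\ \text{ edges}.
\]
This walk is a single $(h-1)$-step. All these vertices are born at ancestors of $t$. By Lemma~\ref{lem:agree}(b), the node $t_{h-1}=\pi_{h-1}(Q(t_h))$ takes at most $J$ values per piece, and thus at most $2cJ^2$ values in total.

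Now let $2\le g\le h-1$, and consider schedules that share the node $t_g$. Their vertices $Q(t_g)$ have pairwise $\delta_{t_g}$-distance at most $\rho+2$. By Claim~\ref{clm:link} they are at most $\lambda(\rho+2)\le\rho_{g-1}$ edges apart, which is one $(g-1)$-step. So each value of $t_g$ leads to at most $J$ values of $t_{g-1}$. Altogether $t_1$ takes at most $2cJ^h$ values. Summing over $h\le q$ proves the lemma.
\end{proof}

\subsection{Bounding the number of hops}
\begin{lemma}\label{lem:jump}
Every schedule satisfies $\hop(Q(t_{i+1}),Q(t_1))\le A$.
\end{lemma}

\begin{proof}
Let $s=t_1$ and $u_1=Q(t_{i+1})$. If $u_1\notin U_s$, then $u_1=Q(s)$ and we are done. Otherwise $u_1$ was offered a label with mark $s$, so the label it accepted has mark $\preceq s$.

We construct a sequence $u_1,u_2,\dots$ as follows. Suppose that $u_j\in U_s$ has a label with mark $\preceq s$. Choose a schedule that offered this label to $u_j$, and call its thread $Q_j$. Follow its ray from $u_j$ toward its end, which lies outside $U_s$. Let $u_{j+1}$ be the first vertex reached that is outside $U_s$ or does not have the label of $u_j$. Then $\hop(u_j,u_{j+1})\le1$. Applying Claim~\ref{clm:ray} to $u_j$ and to the predecessor of $u_{j+1}$ gives $\delta_s(u_j,u_{j+1})\le2\lambda+3$. If $u_{j+1}\in U_s$, then it was offered the label of $u_j$ and accepted a strictly smaller one, so we can continue.

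Suppose first that $u_j\notin U_s$ for some $j\le\nu$. Then $\delta_s(u_j,Q(s))\le(\nu-1)(2\lambda+3)+1\le\rho$. Claim~\ref{clm:link} gives $\hop(u_1,Q(s))\le\nu+\lambda\rho\le A$.

Otherwise $u_1,\dots,u_\nu$ all lie in $U_s$. Their $\nu$ labels are distinct and each mark has at most $J$ labels, so more than $4cJ^q$ marks occur. Let $t$ be the top node of the walk that we followed from $u_1$ to $u_\nu$, and let $u^*\in S_t$ be a vertex of this walk. We have $s\preceq t$, and the walk lies in $U_t$. By Claim~\ref{clm:ray}, the node $t$ is in the range of all $\nu$ chosen schedules. Consecutive rays share a vertex of $U_t$. So the same claim shows that the vertices
\[
u_1,\ u^*,\ Q_1(t),\dots,Q_\nu(t)
\]
have pairwise $\delta_t$-distance at most $(2\lambda+2)\nu\le\rho-2$.

By Lemma~\ref{lem:count}, one of the chosen schedules, say the $j$th, has $t$ in its first interval $[t_1,t_2]$. Its mark is $\preceq s$, so $[s,t]$ is $1$-short for $Q_j$. By \eqref{eq:along} we also have $\delta_s(Q_j(s),Q(s))\le1+(\rho-2)+1=\rho$. Now travel through $u_1,u^*,Q_j(t),Q_j(s),Q(s)$ in this order. Claims~\ref{clm:link} and~\ref{clm:base} bound the number of hops by
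\[
\nu+\lambda\rho+6\lambda J\rho_1+\lambda\rho\le A .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:short}
If $[a,b]$ is $i$-short for $Q$, then $\hop(Q(a),Q(b))\le2^{i-1}A$.
\end{lemma}

\begin{proof}
We use induction on $i$. The case $i=1$ is Claim~\ref{clm:base}, so let $i\ge2$.

For $t\in[a,b]$ we try to build a schedule with $t_{i+1}=b$ and $t_i=t$. For $h=i-1,\dots,1$ in turn, consider $z=Q(t_{h+1})$. If $z\notin U_a$, the attempt fails. Otherwise $Q$ continues from $z$ to $O_{\beta(z)}$. By linkedness $z$ is within $\lambda$ edges of $O_{\beta(z)}$, so it is in the domain of $\pi_h$. Set $t_h=\pi_h(z)$. If $t_h\prec a$, the attempt fails. Call $t$ \emph{good} if the attempt never fails. A good node yields a schedule whose mark lies in $[a,t]$ and differs from $t$. The node $a$ is not good.

Suppose that the attempt for $t$ fails at index $h$. Then $[a,t_{h+1}]$ is $h$-short: the guide is the single vertex $z$ for the first kind of failure, and is given by Lemma~\ref{lem:agree}(a) for the second. The intervals $[t_g,t_{g+1}]$ with $h<g<i$ are $g$-short. These intervals together cover $[a,t]$, and shortness passes to subintervals. By induction,
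\begin{equation}\label{eq:bad}
\hop(Q(a),Q(t'))\le\sum_{g<i}2^{g-1}A=(2^{i-1}-1)A\qquad\text{for all }t'\in[a,t].
\end{equation}

If $b$ is not good, we are done by \eqref{eq:bad}. Otherwise let $t$ be the highest good node. Its parent lies in $[a,b]$ and is not good, and the mark $t_1$ of its schedule lies between $a$ and this parent. Lemma~\ref{lem:jump} takes us from $Q(b)$ to $Q(t_1)$ in $A$ hops, and \eqref{eq:bad} takes us from there to $Q(a)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $Q$ be a thread from $x$ to $x'$ with top node $s$. Let $y$ and $y'$ be its first and last vertices in $S_s$. By linkedness, $\hop(y,y')\le\lambda$.

If $x\notin S_s$, let $b=\beta(x)$ and let $a$ be the child of $s$ with $a\preceq b$. Then $Q(a)=y$, and $[a,b]$ is $q$-short, with the part of $Q$ up to $y$ as a guide. Also $\hop(x,Q(b))\le\lambda$ by linkedness. Lemma~\ref{lem:short} gives $\hop(x,y)\le\lambda+2^{q-1}A$. The same argument applies to the reversed thread. Hence $\hop(x,x')\le3\lambda+2^qA\le B$.
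\end{proof}

\section{Building the Hierarchy}\label{sec:build}
\subsection{A recursive procedure}
Let $w\ge2^{10}$ be an integer, and let $G$ have a thread system of length $L\le w$. Assume that each minor of $G$ comes with a tree decomposition whose adhesion sets have size at most $w$. Set $N=w^8$.

We cluster $G$ recursively. A call receives a nonempty set $U$ of unclustered vertices. Its neighbors outside $U$ are already clustered, and lie in at most $N$ clusters. The first call has $U=V(G)$.

\begin{enumerate}
\item Form $G'$ from $G[U]$ by adding one vertex for each cluster adjacent to $U$, joined to the neighbors of that cluster in $U$. Let $Z$ be the set of added vertices. The graph $G'$ is a minor of $G$. Its threads are those of $G[U]$, together with all single vertices and edges.

\item Root the tree decomposition of $G'$. For each vertex of $Z$, and for one vertex of $U$, select a node whose bag contains it. Close the selection under lowest common ancestors. The resulting set $Y$ has at most $2N+2$ nodes, and each component of the tree minus $Y$ is adjacent to at most two nodes of $Y$.

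Let $S_0$ be the union of the bags of $Y$. For each component of the tree minus $Y$, the vertices in its bags that are not in $S_0$ form a \emph{part} $P$. The parts are disjoint and pairwise nonadjacent. The set $\partial P\subseteq S_0$ of neighbors of $P$ lies in at most two adhesion sets, so $|\partial P|\le2w$.

\item For each part $P$, let $H_P$ be the graph on $P\cup\partial P$ in which two vertices are adjacent if some thread inside $P\cup\partial P$ joins them. Apply Lemma~\ref{lem:hull} to $H_P$ with $X_0=\partial P$ and $R=w^2$. This gives a set $X_P$ of at most $22w^3$ vertices, with $\Lambda=O(\log^2w)$. For each edge of $H_P[X_P]$, \emph{choose} one thread inside $P\cup\partial P$ that realizes it.

Call the vertices of $S_0\cup\bigcup_PX_P$ \emph{portals}. Let $S$ consist of the portals and the vertices of the chosen threads. Since $L\le w$,
\begin{equation}\label{eq:size}
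|S\cap P|+|\partial P|\le w^8 .
\end{equation}

\item The \emph{core} is the graph $G'[S\setminus Z]$ with the following thread system: all walks with at most $L^2$ edges whose vertex set has diameter at most $3$ in the thread metric of $G[U]$. Find a clustering of the core, and output its clusters.

\item Recurse on each nonempty set $P\setminus S$. By \eqref{eq:size}, it is adjacent to at most $N$ clusters.
\end{enumerate}

Each call clusters at least one vertex, so the procedure ends with a clustering $\cC$ of $G$. The recursion tree is a hierarchy of $\Gamma=G/\cC$ of width at most $N$, where $S_t$ is the set of clusters output by call $t$.

\begin{lemma}\label{lem:build}
Suppose that every core is given an $h$-clustering, where $1\le h\le w/8$. Then $\cC$ has $\delta$-diameter at most $3h$, and the hierarchy is $(w,\lambda)$-linked with $\lambda=O(h^2\log^2w)$.
\end{lemma}

\begin{proof}
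A cluster output by a call on $U$, or by one of its descendants, has diameter at most $3h$ in the thread metric of $G[U]$. This proves the first assertion. Fix a call $t$. In the rest of the proof, hops are measured in the quotient of $G'[S]$ by the core clusters. This quotient is a subgraph of $\Gamma[S_t\cup\partial_t]$.

Every chosen thread is a core thread or a single edge, so any two of its vertices are at most $h$ hops apart. The ends of a thread of $G'$ are also at most $h$ hops apart if they both lie in $S_0$. This is clear if the thread meets $Z$. Otherwise, replace each of its passages through a part by the chosen thread with the same ends, or delete the passage if its ends coincide. The resulting walk avoids $Z$ and has at most $L^2$ edges. Each of its vertices is within one thread of the original walk. So it is a core thread.

Now suppose that two portals are joined by a walk of $j'\le w^2$ threads of $G'$. Cut each thread at its first and last vertices in $S_0$, if it has any. This divides the walk into pieces, which contain at most $3j'$ threads in total. Each piece either is a thread with both ends in $S_0$, or lies in some $P\cup\partial P$ and has both ends in $X_P$. If a piece of the second kind has $i$ threads, then Lemma~\ref{lem:hull} joins its ends by at most $\Lambda i$ chosen threads. So the two portals are at most $3\Lambda hj'$ hops apart.

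Finally, consider a walk in $\Gamma$ made of $j\le w$ threads, with its ends in $S_t\cup\partial_t$ and its interior in $U_t$. We may assume that it has an interior vertex. Lift each of its threads to $G$, and trim the lift so that only its ends can lie outside $U$. Each lift gives a walk of at most three threads in $G'$. Consecutive lifts meet a common cluster inside $U$, where we connect them by at most $3h$ threads of $G[U]$. The resulting walk has its ends in $S$, and each end is a portal or is joined to a portal along a chosen thread. We obtain two portals joined by $j'\le(3h+3)j+2\le8hj\le w^2$ threads. The ends of the original walk are therefore at most $24\Lambda h^2j+2h$ hops apart.
\end{proof}

\subsection{Bounded treewidth}
\begin{lemma}\label{lem:tw}
For every $\eps>0$ there is a constant $C$ with the following property. For $w\ge4$, every graph of treewidth less than $w$ with a thread system of length $L\le w$ has an $L^\eps(\log w)^C$-clustering.
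\end{lemma}

\begin{proof}
We may assume that $\eps\le1/2$ and that $w$ is large in terms of $\eps$. Run the procedure with tree decompositions of maximum degree three whose bags have at most $w$ vertices. There are at most $3|Y|$ parts, so by \eqref{eq:size} every core has $w^{O(1)}$ vertices. Apply Lemma~\ref{lem:few} to one core thread for each pair of vertices that is joined by one. This gives an $h$-clustering of the core with $h=O(\log w)$.

By Lemma~\ref{lem:build}, the hierarchy is $(w,O(\log^4w))$-linked. Choose $q$ with $1/(q-1)\le\eps$. The bound $B$ of Lemma~\ref{lem:main} is at most $L^\eps(\log w)^{O_\eps(1)}$, which is at most $w$ for large $w$. So that lemma gives a $B$-clustering of $G/\cC$, and we compose it with $\cC$.
\end{proof}

\subsection{Excluded minors}
\begin{proof}[Proof of Theorem~\ref{thm:threads}]
We may assume $\eps\le1/2$. Choose $q$ with $1/(q-1)\le\eps/3$, and set $\eps'=\eps/(16C_q+8)$. Let $w=\max\{\lceil r^\kappa\rceil,L,w_0\}$, where $w_0$ is large in terms of $\eps$. Implicit constants in this proof depend only on $\eps$. Run the procedure with the tree decompositions of Fact~\ref{fact:structure}. We must cluster each core.

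\paragraph{A layering of the core.}
Let $F$ be the union of the following sets: $Z$, the apices of the torsos of $Y$, and the adhesion sets of those tree edges that are incident to $Y$ and lie on a path between two nodes of $Y$. There are at most $2|Y|$ such edges, so $|F|\le w^{10}$.

The set $F$ separates the bags of any two nodes of $Y$. After removing $F$, these bags are therefore disjoint and pairwise nonadjacent. Layer each of them as in Fact~\ref{fact:structure}. For a part $P$, the set $\partial P\setminus F$ is empty or is a clique in one torso of $Y$, so it occupies at most two consecutive layers. Put all of $S\cap P$ into the layer of one vertex of $\partial P\setminus F$, or into layer $0$ if there is none.

This is a layering of the core minus $F$, in which any $w^4$ consecutive layers induce treewidth less than $w^9$. To see this, take tree decompositions of width less than $w^5$ for the torsos restricted to these layers. For each part $P$, the vertices of $\partial P\setminus F$ in these layers form a clique, so they lie in one bag. Attach to this bag a new bag containing them and the vertices of $S\cap P$ in these layers. Its size is bounded by \eqref{eq:size}.

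\paragraph{Clustering the core.}
Core threads have at most $L^2\le w^2$ edges. By Lemma~\ref{lem:tw}, graphs of treewidth less than $w^9$ with such threads have $h_1$-clusterings, where $h_1=L^{2\eps'}(\log w)^{O(1)}\le w$. We cluster the core in three passes.

First, divide the layers into blocks $[jw^4,(j+1)w^4-1]$. Take an $h_1$-clustering of the graph induced by each block, and leave the vertices of $F\setminus Z$ as singletons. The layers of two vertices in one cluster differ by at most $h_1L^2\le w^3$.

Second, for each $j$, consider the clusters that contain a vertex within $L^2$ layers of layer $jw^4$. They lie within $2w^3$ layers of it, so different values of $j$ give disjoint families. Each family induces a subgraph of the quotient of treewidth less than $w^9$. Take an $h_1$-clustering of each such subgraph. A core thread avoiding $F$ lies in one block or in the union of one family. So its ends are now at most $h_1$ hops apart.

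Third, for each pair of vertices of $F\setminus Z$ joined by a core thread, take one such thread. Apply Lemma~\ref{lem:few} to the images of these threads in the current quotient.

A core thread that meets $F$ can be cut at its first and last vertices in $F$. Its ends are therefore at most $2(h_1+1)+O(\log w)$ hops apart. Composing the three passes gives an $h$-clustering of the core, with
\[
h=O(h_1^2\log w)=L^{4\eps'}(\log w)^{O(1)}\le w/8 .
\]

\paragraph{Conclusion.}
Lemma~\ref{lem:build} gives a $(w,\lambda)$-linked hierarchy of $G/\cC$ with $\lambda=L^{8\eps'}(\log w)^{O(1)}$. In Lemma~\ref{lem:main} we then have $B\le L^{\eps/3+8C_q\eps'}(\log w)^{O(1)}\le w$, so $G/\cC$ has a $B$-clustering. Composing it with $\cC$ gives a clustering of $G$ with parameter
\[
(3h+1)(B+1)\le L^{\eps/3+(8C_q+4)\eps'}(\log w)^{O(1)}\le L^\eps(\log rL)^{O(1)} .\qedhere
\]
\end{proof}

\section{Bounding the Distortion}\label{sec:distortion}
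\subsection{Removing the dependence on the thread length}
\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Fix $G$. For $\Delta\in(0,1]$, let $G_\Delta$ be the spanning subgraph formed by the edges of length at most $\Delta$. Call a positive integer $\alpha$ \emph{feasible} if the following holds for every $\Delta\in(0,1]$: the graph $G_\Delta$ has a clustering of $d_G$-diameter at most $\alpha\Delta$, in whose quotient any two vertices with $d_G(u,v)\le\Delta$ are at most $\alpha$ hops apart. Singleton clusters show that $|V(G)|$ is feasible. Let $\alpha$ be the least feasible integer.

Fix $\Delta$, and let $\Delta'=\Delta/(\alpha+1)^2$. Let $\cC$ be a clustering of $G_{\Delta'}$ as in the definition. Set $L=3(\alpha+1)^3$. In $G_\Delta/\cC$, declare a walk to be a thread if it has at most $L$ edges and the union of its clusters has $d_G$-diameter at most $3\Delta$. Single vertices and edges qualify, so this is a thread system.

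Consider a path in $G$ of length at most $\Delta$. Repeatedly split off its longest prefix of length at most $\Delta'$, and then one more edge. This cuts the path into at most $2(\alpha+1)^2+1$ pieces, each of which is a single edge or has length at most $\Delta'$. Replace each piece of the second kind by a path of at most $\alpha$ edges in $G_{\Delta'}/\cC$. We get a walk in $G_\Delta/\cC$ with at most $L$ edges. Every vertex in its clusters is within distance $(\alpha+1)\alpha\Delta'+\alpha\Delta'\le\Delta$ of the original path. So this walk is a thread.

Apply Theorem~\ref{thm:threads} to $G_\Delta/\cC$ with $\eps=1/6$, and let $B=L^{1/6}(\log rL)^C$. The composed clustering of $G_\Delta$ has $d_G$-diameter at most $3B\Delta$. Vertices at distance at most $\Delta$ are at most $B$ hops apart in it. As $\Delta$ was arbitrary, $\lceil3B\rceil$ is feasible. By the minimality of $\alpha$,
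\[
\alpha\le\lceil3B\rceil=O\bigl(\sqrt{\alpha}\,(\log r+\log\alpha)^C\bigr).
\]
Hence $\alpha=O((\log r)^{2C})$. Taking $\Delta=1$ proves the theorem.
\end{proof}

\subsection{From clusters to a terminal minor}
We may assume that $G$ is connected. Let $\ell$ be its length function, and let $D(v)=d_G(v,K)$. As in \cite{Fil18}, the relevant scale at a vertex $v$ is a small fraction of $D(v)$. By rescaling the edges we treat all scales with a single clustering.

\begin{proof}[Proof of Theorem~\ref{thm:spr}]
Take $\alpha\ge1$ from Theorem~\ref{thm:weighted}, and let $\eta=1/(2(\alpha+1)^2)$. Give each edge $uv$ of $G-K$ the new length
\[
\ell'(uv)=\frac{\ell(uv)}{\eta\min\{D(u),D(v)\}} .
\]
Let $G^\circ$ be the spanning subgraph of $G-K$ formed by the edges with $\ell'\le1$, and let $d'$ be its metric. Along an edge $uv$ we have $|\ln D(u)-\ln D(v)|\le\eta\,\ell'(uv)$. Along a path of $\ell'$-length at most $(\alpha+1)^2$, the function $D$ therefore changes by a factor of at most $e^{1/2}<2$. It follows that
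\begin{equation}\label{eq:scale}
d'(u,v)\le(\alpha+1)^2\quad\Longrightarrow\quad D(v)\le2D(u)\ \text{ and }\ d_G(u,v)\le D(u).
\end{equation}

Cluster $G^\circ$ by Theorem~\ref{thm:weighted}, and contract these clusters in $G$. Keep parallel edges, and give the edge coming from $uv$ the weight
\[
\omega(uv)=\ell(uv)+D(u)+D(v).
\]
Let $d_\omega$ be the resulting distance, where each vertex stands for its cluster. We claim that for every vertex $x$ and every terminal $z$,
\begin{equation}\label{eq:omega}
d_G(x,z)\le d_\omega(x,z)\le\gamma\, d_G(x,z),\qquad\text{where }\gamma=O(\alpha^3).
\end{equation}
For the first inequality, follow an $\omega$-shortest path from $x$ to $z$. By \eqref{eq:scale}, moving from any vertex of a cluster to the endpoint $u$ of the next edge $uv$ costs at most $D(u)$ in $G$. So $\omega(uv)$ pays for both this move and the edge.

For the second inequality, cut a shortest path from $x$ to $z$ in $G$ into pieces as follows. A piece that starts at a terminal is a single edge, and for this edge $\omega\le2\ell$. A piece that starts at a non-terminal $y$ consists of the longest subpath of length at most $\eta D(y)/2$, followed by one more edge $e$. On the subpath we have $D\ge D(y)/2$, so it lies in $G^\circ$ and has $\ell'$-length at most $1$. In particular it does not reach $z$, and $e$ exists. The length $p$ of the piece exceeds $\eta D(y)/2$.

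Replace the subpath by a path of at most $\alpha$ edges in the quotient of $G^\circ$. All vertices in the clusters of this path are within $d'$-distance $(\alpha+1)^2$ of $y$. By \eqref{eq:scale}, each of its edges has weight at most $5D(y)$. Also $\omega(e)\le3p+2D(y)$. The piece therefore costs at most $(5\alpha+2)D(y)+3p=O(\alpha^3)\,p$. Summing over the pieces proves \eqref{eq:omega}.

Now take a shortest-path forest for $\omega$ rooted at $K$, and let $f(v)$ be the terminal whose tree contains the cluster of $v$. The preimages of $f$ are connected in $G$, and each contains one terminal. So they define a minor $M$ on $K$. By \eqref{eq:omega},
\[
d_G(v,f(v))\le d_\omega(v,K)\le\gamma D(v).
\]
For every edge $uv$ of $G$ with $f(u)\ne f(v)$, the minor has an edge $\{f(u),f(v)\}$ of length at most $\gamma D(u)+\ell(uv)+\gamma D(v)\le\gamma\,\omega(uv)$. Hence any two terminals $z,z'$ satisfy
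\[
d_M(z,z')\le\gamma\, d_\omega(z,z')\le\gamma^2 d_G(z,z').
\]
The distortion is $O(\alpha^6)=(\log r)^{O(1)}$.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem:color}, \ref{lem:few} and~\ref{lem:hull}}\label{app:tools}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
To form one color class, start with all uncolored points available. Pick an available point, and let $B_j$ be the set of available points within distance $j\sigma$ of it. Some $j\le\log N$ satisfies $|B_{j+1}|\le2|B_j|$. Make $B_j$ a group, make $B_{j+1}$ unavailable, and repeat. The groups are more than $\sigma$ apart, and they contain at least half of the uncolored points. So $\log N+1$ colors suffice.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
For each given thread we maintain a collection of disjoint ranges of positions, called \emph{slices}, whose vertices are unclustered. Initially the whole thread is one slice. When a new cluster meets a slice of a thread, the thread makes a \emph{jump}. Among the positions in its slices, take the first and the last that lie in the cluster, and remove these two and all positions between them from the slices. A jump increases the number of slices by at most one. If a whole slice lies in the cluster, it decreases that number by at least one. A thread with $a$ jumps and $b$ slices has weight $2^a8^b$. We keep the total weight at most its initial value $8m$.

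While a slice remains, let $C_0$ consist of one of its vertices. Let $C_{j+1}$ be the union of all slices that meet $C_j$, and let $W_j$ be the total weight of the threads having such a slice. The sets $C_j$ are nested and connected. Since $8\le W_j\le8m$, some $j=O(\log m)$ satisfies $W_{j+1}\le\frac{21}{20}W_j$. Output $C_{j+1}$ as a cluster. Its $\delta$-diameter is at most $2(j+1)$.

A thread counted in $W_j$ has a whole slice in the cluster, so its weight drops by a factor of at least $4$. The weight of any other thread counted in $W_{j+1}$ grows by a factor of at most $16$. The total weight changes by at most $-\frac34W_j+\frac{15}{20}W_j=0$.

When no slices remain, make the unclustered vertices singletons. Each thread has made at most $\log(8m)$ jumps. The ranges of any two of its jumps are nested or disjoint, so the maximal ones partition the thread. Each of them begins and ends in the same cluster, which gives the hop bound.
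\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hull}]
We first recall that an $n$-vertex graph of girth greater than $2g+1$ has at most $n^{1+1/g}$ edges. Indeed, the balls around any vertex satisfy $|B_{j+1}|\le n^{1/g}|B_j|$ for some $j<g$. The ball $B_{j+1}$ induces a tree, so at most $n^{1/g}|B_j|$ edges meet $B_j$. Delete $B_j$ and repeat.

Let $\Lambda$ be the least even integer that is at least $32\ln(12Rm)\log R$. Start with $X=X_0$. While some pair violates the conclusion, choose such a pair with $d_H$ minimal, and add a shortest path between its vertices to $X$. This path has at least two edges. Its interior avoids the old set $X$, since otherwise one of its two halves would join a closer violating pair.

Suppose that $|X|$ exceeds $11Rm$, and stop when this first happens. Then $n=|X|\le12Rm$. For $1\le i\le\log R$, say that an added path has \emph{class} $i$ if its length lies in $[2^i,2^{i+1})$. Let $a_i$ be the number of such paths. Form a graph on $X$ from all added paths, omitting the last edge of each path that is not of class $i$. This graph has $n-|X_0|+a_i$ edges.

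Given a cycle in this graph, consider the last added path that contributes an edge to it. The cycle must contain this whole path, which therefore has class $i$. The rest of the cycle joins a pair that was violating when the path was added. So the girth exceeds $\Lambda2^i$. Taking $g=\Lambda2^{i-2}\ge\ln n$ above, we get
\[
a_i\le m+n(n^{1/g}-1)\le m+\frac{8n\ln n}{\Lambda2^i}.
\]
Therefore
\[
n\le m+\sum_i2^{i+1}a_i\le5Rm+\frac{16\,n\ln n\log R}{\Lambda}\le5Rm+\frac n2 .
\]
This contradicts $n>11Rm$. So the process ends with a set of the required size.
\end{proof}

\section{Index}\label{app:index}
{\small
\subsubsection*{Preliminaries}
\begin{description}
\item[$L$:] maximum number of edges in a thread.
\item[$\delta$, $\hop$:] distance counted in threads, and distance in the quotient by a clustering.
\item[$B$-clustering:] $\delta$-diameter at most $B$, and at most $B$ hops between the ends of each thread.
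\end{description}

\subsubsection*{Hierarchies}
\begin{description}
\item[$S_t$, $\beta(v)$:] vertices born at $t$, and the birth node of $v$.
\item[$U_t$, $O_t$, $\partial_t$:] vertices born at or below $t$, all other vertices, and those of $O_t$ adjacent to $U_t$.
\item[$\delta_t$:] distance counted in threads whose interior lies in $U_t$.
\item[$W(t)$:] first vertex of the walk $W$ outside $U_t$.
\item[$N$, $R$, $\lambda$:] bound on the width, and the two linkedness parameters.
\end{description}

\subsubsection*{Parameters of Section~\ref{sec:cluster}}
\begin{description}
\item[$J$:] $3\lceil2\log N\rceil$, the bound in Lemma~\ref{lem:agree}.
\item[$q$, $c$:] number of scales, and the ratio between consecutive scales.
\item[$m_h$, $\rho_h$, $\pi_h$:] edge budget and thread budget of an $h$-step, and the agreement map for $h$-steps.
\item[$\nu$, $\rho$, $A$:] number of rays followed in Lemma~\ref{lem:jump}, the distance they cover, and the resulting hop bound.
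\end{description}
}

\end{document}
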